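\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amsfonts, amssymb, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
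\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\RInd}{RInd}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[A two-variable form of the Pappas--Rapoport problem]{On a two-variable form of the Pappas--Rapoport problem: \\ wedge conditions for commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Muthiah, Weekes, and Yacobi proved the conjecture of Pappas and Rapoport that modules over a truncated polynomial ring, subject to a determinant condition, form a reduced scheme. We solve the corresponding problem for modules of rank one over the universal finite quotient of $\CC[x,y]$. Here the determinant condition is insufficient even set theoretically. We impose one wedge condition for each exterior power and prove that the resulting scheme is reduced, irreducible, normal, and Gorenstein. We also find generators for the ideal of the isospectral commuting variety. The main idea is that an equation which cannot be generated by minors would produce higher cohomology after parabolic induction.
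\end{abstract}

\maketitle

\section{Introduction}

A local model is easy to define as a closure and usually hard to define as a functor. One starts from a family of modules that is understood generically, writes down conditions from linear algebra that hold in the family, and asks whether they cut out its closure as a scheme. The basic condition is Kottwitz's, which prescribes a characteristic polynomial. When this fails, one tries conditions on other exterior powers, following Pappas (\cite{Pappas}).

For the standard local model of $GL_d$, Pappas and Rapoport (\cite{PR}) were led to the scheme
\[
\cN_{n,e}=\{X\in\Mat_{n\times n}\mid X^e=0,\ \det(\lambda-X)=\lambda^n\}.
\]
They conjectured that it is reduced. Weyman proved this in characteristic zero (\cite{Weyman02}), and Muthiah, Weekes, and Yacobi proved it in general (\cite{MWY}). The ring acting here has one generator, which is what allows the last authors to work in the affine Grassmannian.

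In this paper the ring has two generators. Let $A_k=\CC[x_1,y_1,\dots,x_k,y_k]$, and let $\Gamma_k=A_k^{S_k}$. If $D$ is a commutative $\CC$-algebra and $M$ is a $D[x,y]$-module, then $D\otimes A_k$ acts on the $k$-th tensor power of $M$ over $D$. Hence $D\otimes\Gamma_k$ acts on $\Wedge^k_DM$, and we write $\Ann(\Wedge^kM)\subseteq D\otimes\Gamma_k$ for the annihilator. A $D$-point of the Hilbert scheme $\Hilb_n$ of the plane is a quotient algebra $B$ of $D[x,y]$ that is locally free of rank $n$. A pair of commuting $n\times n$ matrices $X,Y$ makes $D^n$ into a $D[x,y]$-module. We consider the functor
\begin{equation}\label{eq:X}
\cX_n(D)=\left\{(B,X,Y)\ \middle|\ XY=YX,\quad \Ann(\Wedge^kB)\subseteq\Ann(\Wedge^kD^n)\ \text{ for }1\le k\le n\right\}.
\end{equation}
It is represented by a closed subscheme of $\Hilb_n\times\Mat_{n\times n}^2$. Our main result (Theorem \ref{thm:main}) is that \emph{for every $n$, the scheme $\cX_n$ is reduced, irreducible, normal, and Gorenstein.}

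Thus the conditions \eqref{eq:X} cut out, as a scheme, the closure of the locus where the module is free of rank one over $B$. The same argument gives generators for the ideal of the isospectral commuting variety of $\mathfrak{gl}_n$ (Corollary \ref{cor:isospectral}).

The result has two limitations. We work over $\CC$, because our inputs use Hodge theory and the $n!$ theorem, so we obtain no new flatness statement for Shimura varieties. We also treat only modules of the same length as $B$. In particular, our theorem is an analogue of that of \cite{MWY} and does not contain it.

\subsubsection{Work of Haiman, Ginzburg, and Sempliner--Yang}
Haiman proved that the isospectral Hilbert scheme is normal and Gorenstein, and described its ideal by means of alternating tensors (\cite{Haiman01}). Ginzburg proved that the \emph{normalization} of the isospectral commuting variety is Gorenstein (\cite{Ginzburg}). Recently Sempliner and Yang proved that the scheme $XY=YX$ is normal and Cohen--Macaulay (\cite{SY}), settling the problem of Artin and Hochster. These results do not give equations for the isospectral commuting variety or for the closure considered here. For a single matrix, the principle that equations should be linear combinations of minors goes back to De Concini and Procesi (\cite{DP}), and Weyman proved it for nilpotent orbit closures (\cite{Weyman89}). Our contribution is to establish this principle for two commuting matrices in the two cases above.

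\subsection{How the space $\cX_n$ appears}

The discussion in this subsection is not used in the proofs. Suppose first that there is one variable, so that $B=D[x]/(Q)$ with $Q$ monic of degree $n$. The condition for $k=1$ says that $Q(X)=0$, and the condition for $k=n$ says that $\det(\lambda-X)=Q(\lambda)$. These are the two equations of Pappas and Rapoport. As $Q$ varies they define the graph of the characteristic polynomial map, whose target is both the Hilbert scheme and the symmetric product of the line.

For the plane these two targets differ. A commuting pair has a spectrum in the symmetric product, but the map $(X,Y)\mapsto\CC[X,Y]$ to the Hilbert scheme is only rational. The distinction matters, for example, in the construction of spectral surfaces by Chen and Ng\^o (\cite{CN}). Our theorem says that $\cX_n$ is the closure of the graph of this rational map.

The intermediate values of $k$ are now necessary. Take $n=4$ and $B=\CC[x,y]/(x^3,xy,y^2)$. Let $X=0$, and let $Y$ be nilpotent of Jordan type $(2,2)$. The conditions for $k=1$ and $k=4$ hold. But $y$ has rank one on $B$, so $y_1y_2$ annihilates $\Wedge^2B$, whereas $\Wedge^2Y\neq0$.

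\subsection{Our approach}

Let $R_n$ be the coordinate ring of the normalized isospectral commuting variety. We first apply the McKay correspondence to $R_n$. The result is a Cohen--Macaulay sheaf $\cU$, which is the structure sheaf of the normalization of the graph closure (Proposition \ref{prop:U}). So it is enough to find generators and relations for $R_n$.

For this we compare different values of $n$. A module $F$ over the commuting scheme of size $m$ can be induced, together with $R_k$, to a complex $F*R_k$ on matrices of size $m+k$. This is the Hall product of Schiffmann and Vasserot (\cite{SV}, see also \cite{PS}). Our key step (Proposition \ref{prop:key}) is that a minimal generator of $F$ of highest weight $\mu$ with $\mu_1\ge2$ forces $F*R_k$ to have higher cohomology for $k=\sum_i\max(\mu_i-1,0)$. The reason is that such a generator gives a class in degree $k$ on $\Hilb_k$, while the fibers of the Hilbert--Chow morphism have dimension at most $k-1$.

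By Ginzburg's theorem, $R_m*R_k=R_{m+k}$ has no higher cohomology. We apply the key step first to $R_m$ and then to its module of relations. Transposing matrices gives the opposite bound $\mu_m\ge-1$. The two bounds together say that the relations transform like minors (Proposition \ref{prop:presentation}), and classical invariant theory then identifies them with the wedge conditions.

\section{Preliminaries}

\subsection{Commuting matrices and associated schemes}\label{sec:commuting}

Let $V=\CC^n$, $G=G_n=GL(V)$, and $\fg=\End(V)$. Let $\fC_n\subset\fg\times\fg$ be the scheme defined by $XY=YX$, and let $C_n$ be its coordinate ring, graded by total degree. For $a\in\Gamma_k$ we write $a(X,Y)\in C_n\otimes\End(\Wedge^kV)$ for the operator by which $a$ acts. We use the same notation for the action of $a\in A_n$ on $V^{\otimes n}$. The action of $\Gamma_n$ on $\Wedge^nV$ defines the spectrum map $\fC_n\to\Sigma_n=\Spec\Gamma_n$.

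We call a $C_n$-module $F$ \emph{admissible} if it is $G$-equivariant, the scalar matrices act trivially, and it is non-negatively graded with finite-dimensional pieces. Its irreducible constituents $V_\mu$ have highest weights $\mu_1\ge\dots\ge\mu_n$ with sum zero. We say that $\mu$ is a \emph{generating weight} of $F$ if $V_\mu$ occurs in $F\otimes_{C_n}\CC$. By Nakayama's lemma, $F$ is generated by the isotypic components of its generating weights.

Put $E_n=V^{\otimes n}\otimes(\det V)^{-1}$. For $\mu$ with sum zero, $(V_\mu\otimes E_n)^G\ne0$ if and only if $\mu_1\le1$. We say that $\mu$ has \emph{minor type} if $\mu_1\le1$ and $\mu_n\ge-1$. These are exactly the highest weights that occur in $\End(\Wedge^kV)$ for some $1\le k\le n$.

\begin{Proposition}\label{prop:FFT}
Every element of $(C_n\otimes\End(\Wedge^kV))^G$ is a $\Gamma_n$-linear combination of the operators $a(X,Y)$ with $a\in\Gamma_k$.
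\end{Proposition}

\begin{proof}
Since $G$ is reductive, such an element lifts to an equivariant map $\fg\times\fg\to\End(V^{\otimes k})$. By the first fundamental theorem (\cite{Procesi}), these maps are spanned by products of traces of words in $X,Y$ with operators $\sigma\circ(w_1\otimes\dots\otimes w_k)$, where $\sigma\in S_k$ and the $w_i$ are words. On $\fC_n$ the words are monomials, and their traces come from power sums in $\Gamma_n$. Composing on both sides with the antisymmetrizer replaces $\sigma$ by a sign and symmetrizes $w_1\otimes\dots\otimes w_k$.
\end{proof}

The scheme $\Hilb_n$ is smooth and irreducible of dimension $2n$, with trivial canonical bundle. Let $\cB$ be its universal algebra. The Hilbert--Chow morphism $\Hilb_n\to\Sigma_n$ is projective. Its fiber over a cycle with $\ell$ distinct points has dimension $n-\ell$ (\cite{Briancon}).

Let $\fC_n^\circ\subset\fC_n$ be the open subscheme of pairs that have a cyclic vector. The scheme of commuting pairs with a chosen cyclic vector is smooth and surjective over $\fC_n^\circ$, and it is a $G$-torsor over $\Hilb_n$. Therefore $(X,Y)\mapsto\CC[X,Y]$ defines a smooth surjection
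\[
\alpha:\fC_n^\circ\to\Hilb_n
\]
whose fibers are $G$-orbits. In particular $\fC_n^\circ$ is smooth and irreducible of dimension $n^2+n$. On it, the $\cO[x,y]$-modules $V\otimes\cO$ and $\alpha^*\cB$ are locally isomorphic.

\begin{Proposition}\label{prop:dimension}
The scheme $\Hilb_n\times_{\Sigma_n}\fC_n$ has dimension at most $n^2+n$. The part lying over $\fC_n\setminus\fC_n^\circ$ has dimension at most $n^2+n-2$.
\end{Proposition}

\begin{proof}
First consider commuting nilpotent $m\times m$ matrices. If $X$ has $s$ Jordan blocks, then the semisimple quotient of its centralizer is a product of matrix algebras whose sizes add up to $s$. So the nilpotent elements of the centralizer form an irreducible subset of codimension $s$. The pairs with $X$ of a given Jordan type thus form an irreducible set of dimension $m^2-s$.

If $s=1$, every such pair is cyclic. If $X$ has type $(a,b)$ with $a\ge b$, the general pair is cyclic, since $\CC[x,y]/(x^a,x^by,y^2)$ gives a cyclic one. Hence the nilpotent pairs have dimension $m^2-1$, and the non-cyclic ones have dimension at most $m^2-3$.

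Now decompose $V$ into generalized eigenspaces. We find that the fiber of $\fC_n$ over a cycle with $\ell$ distinct points has dimension $n^2-\ell$, and its non-cyclic part has dimension at most $n^2-\ell-2$. The preimage in $\Hilb_n$ of the set of such cycles has dimension $n+\ell$.
\end{proof}

\subsection{The Procesi bundle}

The \emph{isospectral Hilbert scheme} is the reduced fiber product of $\Hilb_n$ and $\Spec A_n$ over $\Sigma_n$. Let $\cP$ be the direct image of its structure sheaf on $\Hilb_n$. It is a quotient of $\cB^{\otimes n}$, and hence of $\cO\otimes A_n$. The graded algebra $\cH_n=A_n\rtimes S_n$ acts on $\cP$ on the left and on $\cP^*$ on the right.

\begin{Theorem}\label{thm:Haiman}\
\begin{enumerate}[\upshape(i)]
\item {\upshape\cite{Haiman01}} The isospectral Hilbert scheme is normal, and $\cP$ is locally free of rank $n!$. Its invariant part is $\cO$, its alternating part is $\Wedge^n\cB$, and multiplication followed by alternation is a perfect pairing $\cP\otimes\cP\to\Wedge^n\cB$.
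\item {\upshape\cite{BKR,Haiman02}} The bundle $\cP$ is a tilting generator with $\End(\cP)=\cH_n$. Thus $\Ext^{>0}(\cP,\cP)=0$, and evaluation is an isomorphism $\cP^*\boxtimes^L_{\cH_n}\cP\to\cO_\Delta$ on $\Hilb_n\times\Hilb_n$.
\item {\upshape\cite[\S7]{BAL}} The natural map $A_n\otimes A_n\to H^0(\Hilb_n,\cP\otimes\cP)$ is surjective.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:amplitude}
Let $\cK$ be a bounded complex of quasi-coherent sheaves on $\Hilb_n$. If $H^i(\cP\otimes\cK)=0$ for all $i>0$, then $\Ext^n(\cP,\cK)=0$.
\end{Corollary}

\begin{proof}
By (ii) we have $\cK\simeq\cP^*\otimes^L_{\cH_n}\RG(\cP\otimes\cK)$, so $\cK$ has no cohomology sheaves in positive degree. The scheme $\Hilb_n$ is projective over an affine scheme, with fibers of dimension at most $n-1$. Therefore $H^n(\cP^*\otimes\cK)=0$.
\end{proof}

\subsection{Alternative description of $\cX_n$}

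Embed $\Gamma_k$ in $A_n$ using the first $k$ pairs of variables. Let $\cA_k$ be the kernel of $\cO\otimes\Gamma_k\to\cP$.

\begin{Proposition}\label{prop:representable}
For every $D$-point $B$ of $\Hilb_n$, the ideal $\Ann(\Wedge^kB)$ is the pullback of $\cA_k$. Hence $\cX_n$ is the closed subscheme of $\Hilb_n\times\fC_n$ defined by the matrix entries of the operators $a(X,Y)$, where $1\le k\le n$ and $a$ is a local section of $\cA_k$.
\end{Proposition}

\begin{proof}
Rings of multisymmetric polynomials are generated by power sums, so $A_n^{S_k\times S_{n-k}}$ is generated by $\Gamma_k$ and $\Gamma_n$. The latter acts on $\cP$ by scalars. The image of $\cO\otimes\Gamma_k$ is therefore the direct summand $\cP^{S_k\times S_{n-k}}$. It follows that the pullback of $\cA_k$ is the kernel of $D\otimes\Gamma_k\to\cP_D$.

Sections of $\cA_k$ annihilate the vector bundle $\Wedge^k\cB$ over the locus of distinct points, and hence everywhere. Conversely, suppose that $a\in D\otimes\Gamma_k$ annihilates $\Wedge^kB$. For each $b\in B^{\otimes n}$, the alternation of $ab$ over $S_k$ vanishes, so its alternation over $S_n$ vanishes too. By the perfect pairing of Theorem \ref{thm:Haiman}(i), the image of $a$ in $\cP_D$ is zero.
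\end{proof}

\subsection{The isospectral commuting variety}

The \emph{isospectral commuting variety} is the reduced fiber product of $\fC_n$ and $\Spec A_n$ over $\Sigma_n$. It is irreducible of dimension $n^2+n$ (\cite{Ginzburg}). Let $R_n$ be the coordinate ring of its normalization. This is an admissible $C_n$-module with a commuting action of $\cH_n$.

Let $\fq\subseteq\fg$ be a Lie subalgebra, and let $\fr$ be a subspace containing $[\fq,\fq]$. We write
\[
K(\fq,\fr)=\CC[\fq\times\fq]\otimes\Wedge^\bullet\fr^*
\]
for the Koszul dg algebra of the commutator map $\fq\times\fq\to\fr$. Here $\fr^*$ has cohomological degree $-1$ and internal degree $2$. Let $\bB\subset G$ be the group of upper triangular matrices, with Lie algebra $\fb$ and nilradical $\fn$. Diagonal entries give a map $A_n\to\CC[\fb\times\fb]^{\bB}$. We write $\RInd_\bB^G$ for the cohomology of the associated complex of sheaves on $G/\bB$.

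\begin{Theorem}[{\cite[Theorem 1.3.4 and \S\S3--4]{Ginzburg}; see also \cite[\S2]{BG}}]\label{thm:Ginzburg}
The ring $R_n$ is Gorenstein, and in particular Cohen--Macaulay. The cohomology of $\RInd_\bB^GK(\fb,\fn)$ is concentrated in degree zero, where it is isomorphic to $R_n$ as a graded $G$-equivariant algebra over $\CC[\fg\times\fg]\otimes A_n$.
\end{Theorem}

The next statement is a consequence of the normality of $\fC_n$, due to Sempliner and Yang (\cite{SY}). Over $\CC$ it can also be deduced quickly from Theorem \ref{thm:Ginzburg}, and we include this deduction.

\begin{Proposition}\label{prop:summand}
The map $C_n\to R_n$ is a split injection of admissible $C_n$-modules.
\end{Proposition}

\begin{proof}
Let $\pi:G\times^\bB(\fb\times\fb)\to\fg\times\fg$ be the projection, and let $\cK_\fb$ be the complex on its source given by $K(\fb,\fb)$. Put $\cK_\fg=K(\fg,\fg)$. Restriction gives a morphism $\iota:\cK_\fg\to\mathrm{R}\pi_*\cK_\fb$. The complex $K(\fb,\fb)$ is filtered with quotients $\Wedge^j(\fb/\fn)^*\otimes K(\fb,\fn)[j]$ for $j\ge0$. So Theorem \ref{thm:Ginzburg} identifies $H^0(\iota)$ with the map $C_n\to R_n$.

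The canonical bundle of $G\times^\bB(\fb\times\fb)$ is associated to $\det\fn\otimes(\det\fb)^{-2}=(\det\fb)^{-1}$, in internal degree $2\dim\fb$. This is the last term of $\cK_\fb$. The self-duality of Koszul complexes therefore gives graded equivariant isomorphisms $\DD\cK_\fb\simeq\cK_\fb[n^2]$ and, likewise, $\DD\cK_\fg\simeq\cK_\fg[n^2]$, where $\DD$ is Grothendieck duality. As $\pi$ is proper, dualizing $\iota$ gives a morphism $\mathrm{R}\pi_*\cK_\fb\to\cK_\fg$. On $H^0$ it is a $C_n$-linear equivariant map $\tau:R_n\to C_n$ of degree zero. In particular $\tau(1)$ is a scalar, and it suffices to show that this scalar is not zero.

Where $X$ has distinct eigenvalues, $\operatorname{ad}X$ is invertible on $\fg/\fb$. There $\iota$ is pullback along the finite \'etale cover that orders the eigenvalues of $X$, so it is a split injection. Hence $\tau$ is generically surjective.

Now restrict to the larger open set where the $n$ points of the spectrum are distinct. Over it, $\Spec R_n$ is $G/T\times\Omega$, where $T$ is the diagonal torus and $\Omega\subset\Spec A_n$ is the set of distinct $n$-tuples. This is an \'etale cover of its image in $\fC_n^\circ$. So $\tau(r)=\operatorname{Tr}(ur)$ for a unique function $u$ on $G/T\times\Omega$, and $u$ is nonzero, $G$-invariant, and of degree zero. The complement of $\Omega$ has codimension at least two, so $u$ is a constant. Thus $\tau(1)=n!\,u\ne0$.
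\end{proof}

\subsection{Parabolic induction}

Let $n=m+k$, and write $V=V'\oplus V''$ with $\dim V'=m$ and $\dim V''=k$. Let $\bP\supset\bB$ be the stabilizer of $V'$. Its Levi quotient is $\bL=G_m\times G_k$, and its Lie algebra $\fp$ has nilradical $\fu=\Hom(V'',V')$. The projection $\fp\to\fl$ makes $K(\fl,\fl)$ a subalgebra of $K(\fp,\fp)$. For an $\bL$-equivariant dg module $M$ over $K(\fl,\fl)$, we define the $\bP$-equivariant complex
\begin{equation}\label{eq:KM}
K(M)=K(\fp,\fp)\otimes_{K(\fl,\fl)}M=\Wedge^\bullet\fu^*\otimes\Sym(\fu^*\oplus\fu^*)\otimes M.
\end{equation}
The second equality is one of graded $\bL$-modules. The functor $K$ is exact and preserves quasi-isomorphisms. Since $H^0K(\fl,\fl)=C_m\otimes C_k$, for an admissible $C_m$-module $F$ we may set
\[
F*R_k=\RInd_\bP^GK(F\otimes R_k).
\]
This is a complex of modules over $\CC[\fg\times\fg]\otimes A_k$. A short exact sequence in $F$ gives a long exact sequence of cohomology.

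\begin{Proposition}\label{prop:Hall}
We have $R_m*R_k\simeq R_{m+k}$, compatibly with the unit elements and with the action of $\CC[\fg\times\fg]\otimes A_m\otimes A_k$.
\end{Proposition}

\begin{proof}
Let $\bB_0\subset\bL$ be the image of $\bB$, with Lie algebra $\fb_0$ and nilradical $\fn_0$. By Theorem \ref{thm:Ginzburg} and truncation, $R_m\otimes R_k$ is quasi-isomorphic to $\RInd_{\bB_0}^\bL K(\fb_0,\fn_0)$ as an equivariant dg module over $K(\fl,\fl)\otimes A_n$. The preimages of $\fb_0$ and $\fn_0$ in $\fp$ are $\fb$ and $\fn$, so
\[
K(\fp,\fp)\otimes_{K(\fl,\fl)}K(\fb_0,\fn_0)=K(\fb,\fn).
\]
Since $\bP/\bB=\bL/\bB_0$, the projection formula gives $K(R_m\otimes R_k)\simeq\RInd_\bB^\bP K(\fb,\fn)$. Apply $\RInd_\bP^G$ and use Theorem \ref{thm:Ginzburg} again.
\end{proof}

\section{The main proof}

Define a coherent sheaf on $\Hilb_n\times\fC_n$ by
\[
\cU=\cU_n=\cP^*\boxtimes_{\cH_n}R_n.
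\]
As $\fC_n$ is affine, we also regard $\cU$ as a quasi-coherent sheaf on $\Hilb_n$ with an action of $C_n$. Let $\varepsilon\in H^0(\cP^*)$ be the averaging map $\cP\to\cO$. Let $j:\fC_n^\circ\to\Hilb_n\times\fC_n$ be the graph of $\alpha$.

\begin{Proposition}\label{prop:U}
The sheaf $\cU$ is Cohen--Macaulay of pure dimension $n^2+n$. There is an isomorphism $\cU\cong j_*\cO_{\fC_n^\circ}$ taking $\varepsilon\otimes1$ to $1$. Moreover, $\RG(\Hilb_n,\cP\otimes\cU)=R_n$.
\end{Proposition}

\begin{proof}
The sheaf $\cP^*\boxtimes R_n$ is Cohen--Macaulay of pure dimension $2n+n^2+n$. It carries two actions of $A_n$, and $\cP^*\boxtimes^L_{A_n}R_n$ is the Koszul complex of the $2n$ differences between the two actions of the variables. The quotient $\cP^*\boxtimes_{A_n}R_n$ is supported on $\Hilb_n\times_{\Sigma_n}\fC_n$. By Proposition \ref{prop:dimension}, the differences form a regular sequence. So the Koszul complex is a resolution, and the quotient is Cohen--Macaulay of pure dimension $n^2+n$.

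Taking $S_n$-coinvariants picks out a direct summand. This proves the first assertion, and shows that $\cU=\cP^*\boxtimes^L_{\cH_n}R_n$. The last assertion follows because $\RG(\cP\otimes\cP^*)=\cH_n$.

The pullback of the isospectral Hilbert scheme along the smooth map $\alpha$ is normal, so it is the part of the isospectral commuting variety over $\fC_n^\circ$. Thus $R_n$ restricts to $\alpha^*\cP$. By Theorem \ref{thm:Haiman}(ii), evaluation identifies the restriction of $\cU$ to $\Hilb_n\times\fC_n^\circ$ with the structure sheaf of the graph of $\alpha$. The rest of the support of $\cU$ has codimension at least two, by Proposition \ref{prop:dimension}. Being Cohen--Macaulay, $\cU$ is the direct image of this restriction.
\end{proof}

The next statement is a version on $\Hilb_n$ of the restriction theorems for small representations of Broer (\cite{Broer}) and Ginzburg (\cite[\S1]{Ginzburg}). Let $S_n$ act on $E_n$ by signed permutations of the factors, so that $\End_G(E_n)=\CC S_n$. Let $\delta\in E_n$ be a nonzero $G$-invariant vector.

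\begin{Proposition}\label{prop:small}
The map $a\mapsto a(X,Y)\delta$, for $a\in A_n$, induces an isomorphism $\cP\to(\cU\otimes E_n)^G$. It is equivariant for $S_n$ and for scaling of the plane.
\end{Proposition}

\begin{proof}
Put $\cV=(\cU\otimes E_n)^G$. By Proposition \ref{prop:U}, a section of $\cV$ over an open set $O$ is an equivariant map $\alpha^{-1}(O)\to E_n$. A local basis of $\cB$ gives a section of $\alpha$, and the fibers of $\alpha$ are orbits. So evaluation embeds $\cV$ in the vector bundle $\cB^{\otimes n}\otimes(\det\cB)^{-1}$. When $B$ is reduced, the values are fixed by a maximal torus. Hence $\cV$ has rank at most $n!$.

The composite $\cO\otimes A_n\to\cV\subset\cB^{\otimes n}\otimes(\det\cB)^{-1}$ factors through $\cP$, since it does so generically. We claim that the resulting map from $\cP$ is injective on the fiber at $B$ whenever $B$ has at least $n-1$ distinct points. It is enough to show that $A_n\delta$ has dimension at least $n!$ in that fiber.

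If $B=\CC^n$, then $\delta$ has a nonzero component in $n!$ local factors of $B^{\otimes n}$. If $B=\CC[t]/(t^2)\times\CC^{n-2}$, then it has a nonzero component in $n!/2$ factors of the form $\CC[t_1,t_2]/(t_1^2,t_2^2)$. Each component is a multiple of $t_1-t_2$, which generates an ideal of dimension two. This proves the claim.

Outside a set of codimension two, $\cP$ is therefore a subbundle of rank $n!$ contained in $\cV$, and so equals $\cV$. As $\cP$ is locally free and $\cV$ is torsion-free, they are equal everywhere. The equivariance is clear from the formula.
\end{proof}

\begin{Proposition}\label{prop:key}
Let $F$ be an admissible $C_m$-module such that $H^i(F*R_k)=0$ for all $i>0$ and all $k\ge1$. Then every generating weight $\mu$ of $F$ satisfies $\mu_1\le1$.
\end{Proposition}

\begin{proof}
Suppose that $\mu$ is a generating weight with $\mu_1\ge2$. Set
\[
k=\sum_i\max(\mu_i-1,0)\ge1,\qquad n=m+k.
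\]
We will construct a complex $W^\bullet$ of representations of $G_k$, and show that $H^k(W^\bullet)$ is both nonzero and zero.

\emph{Step 1: the complex.} By Frobenius reciprocity, $(E_n\otimes(F*R_k))^{G_n}$ is the cohomology of $\bP$ with coefficients in $E_n\otimes K(F\otimes R_k)$. It is computed by the $\bL$-invariants in the total Chevalley--Eilenberg complex of $\fu$.

Form the same Chevalley--Eilenberg complex with $C_k$ in place of $R_k$. Let $Q^\bullet$ be its invariants under $G_m$ and the center of $G_k$. Since $\fu$ acts trivially on $\CC[\fl\times\fl]$, this is a complex of graded $G_k$-equivariant $C_k$-modules, and
\begin{equation}\label{eq:Q}
(E_n\otimes(F*R_k))^{G_n}\simeq(R_k\otimes_{C_k}Q^\bullet)^{G_k}.
\end{equation}

Let $T_d\subset(V'\oplus V'')^{\otimes n}$ be the part with exactly $d$ factors $V''$. Recall that $\fu^*=V'^*\otimes V''$. By \eqref{eq:KM} we have $Q^i=C_k\otimes W^i$, where
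\begin{equation}\label{eq:W}
W^i=\bigoplus_{\substack{a+b+c+d=k\\ c-a=i}}
\Big(\Wedge^a\fu^*\otimes\Sym^b(\fu^*\oplus\fu^*)\otimes\Wedge^c\fu^*\otimes T_d\otimes(\det V)^{-1}\otimes F\Big)^{G_m}.
\end{equation}
Here $a$ is the Koszul degree and $c$ is the Chevalley--Eilenberg degree. The condition $a+b+c+d=k$ expresses invariance under the center of $G_k$.

Two facts can be read from \eqref{eq:W}. First, $W^i=0$ for $|i|>k$. Second, $W^i\otimes\det V''$ is a polynomial representation of $G_k$ of degree $k$, so $W^i$ is a direct sum of summands of $E_k$. We give $W^\bullet=\CC\otimes_{C_k}Q^\bullet$ the induced differential.

\emph{Step 2: $H^k(W^\bullet)\ne0$.} The complex $W^\bullet$ is an exact functor of $F$, so its top cohomology $H^k$ is a right exact functor. There is a surjection $F\to V'_\mu$, where the matrix entries act by zero on the target. In this step we may therefore assume that $F=V'_\mu$.

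Put $s=a+b+c$. As a representation of $G_m$, the expression in parentheses in \eqref{eq:W} embeds in a sum of copies of
\begin{equation}\label{eq:mixed}
V'_\mu\otimes(\det V')^{-1}\otimes V'^{\otimes(m+s)}\otimes(V'^*)^{\otimes s}.
\end{equation}
The weight $(\mu_1-1,\dots,\mu_m-1)$ has positive entries with sum $k$ and negative entries with sum $-(m+k)$. By Pieri's rule, \eqref{eq:mixed} has nonzero invariants if and only if $s\ge k$. So only terms with $d=0$ contribute.

The space $W^k$ is the term with $c=k$. Its zero weight space for $G_k$ is the space of invariants in \eqref{eq:mixed} with $s=k$, so $W^k\ne0$. The space $W^{k-1}$ is the term with $(a,b,c,d)=(0,1,k-1,0)$. On it the Koszul differential vanishes because $a=0$. For the Chevalley--Eilenberg differential, note that $\fu$ is abelian and annihilates $T_0$. It sends a linear function on $\fp\times\fp$ to a linear function on $\fl\times\fl$, and these act by zero on $V'_\mu\otimes\CC$. Hence $W^{k-1}\to W^k$ is zero, and $H^k(W^\bullet)=W^k\ne0$.

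\emph{Step 3: $H^k(W^\bullet)=0$.} We return to the original $F$. Consider the bounded complex
\[
\cK=(\cU_k\otimes_{C_k}Q^\bullet)^{G_k},\qquad \cK^i=(\cU_k\otimes W^i)^{G_k},
\]
of quasi-coherent sheaves on $\Hilb_k$. By Proposition \ref{prop:U}, $\RG(\cP\otimes\cK)$ is the complex \eqref{eq:Q}. By hypothesis it has no cohomology in positive degree. Corollary \ref{cor:amplitude} gives $\Ext^k(\cP,\cK)=0$.

By Proposition \ref{prop:small}, each $\cK^i$ is a direct sum of summands of $\cP$. Since $\Ext^{>0}(\cP,\cP)=0$, the groups $\Ext^i(\cP,\cK)$ are computed by the complex of graded right $\cH_k$-modules $N^i=\Hom(\cP,\cK^i)$. Thus $N^{k-1}\to N^k$ is surjective. Moreover, the natural map
\[
\Hom_{G_k}(E_k,W^i)\otimes_{\CC S_k}\cH_k\longrightarrow N^i
\]
is an isomorphism, because this is so when $W^i$ is replaced by $E_k$.

The differential of $Q^\bullet$ is the sum of the differential of $W^\bullet$ and a map whose coefficients in $C_k$ have positive degree. The second map sends a generator of $N^{k-1}$ to a combination of generators of $N^k$ of smaller internal degree. So it vanishes modulo the ideal of elements of positive degree in $\cH_k$. Reducing modulo this ideal, we see that
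\[
\Hom_{G_k}(E_k,W^{k-1})\longrightarrow\Hom_{G_k}(E_k,W^k)
\]
is surjective. Every constituent of $W^k$ occurs in $E_k$, so $W^{k-1}\to W^k$ is surjective. This contradicts Step~2.
\end{proof}

\begin{Proposition}\label{prop:presentation}
For every $n$, the map $A_n\otimes C_n\to R_n$ is surjective. All generating weights of its kernel $I_n$ have minor type.
\end{Proposition}

\begin{proof}
By Propositions \ref{prop:Hall} and \ref{prop:key}, the generating weights of $R_n$ satisfy $\mu_1\le1$. For surjectivity it is therefore enough to show that
\[
(A_n\otimes C_n\otimes E_n)^G\longrightarrow(R_n\otimes E_n)^G
\]
is surjective. Propositions \ref{prop:U} and \ref{prop:small} identify the target with $H^0(\cP\otimes\cP)$. Under this identification, the image of $b\otimes a(X,Y)\delta$ is $b\otimes a$ for $a,b\in A_n$. These elements span, by Theorem \ref{thm:Haiman}(iii).

Next fix $k\ge1$. By Propositions \ref{prop:summand} and \ref{prop:Hall}, $C_n*R_k$ is a direct summand of $R_{n+k}$, so it is concentrated in degree zero. The same then holds for $(A_n\otimes C_n)*R_k=A_n\otimes(C_n*R_k)$. The long exact sequence shows that $H^i(I_n*R_k)=0$ for $i\ge2$, and that $H^1(I_n*R_k)$ is the cokernel of
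\[
A_n\otimes H^0(C_n*R_k)\longrightarrow R_{n+k}.
\]
The image of this map contains $1$. It is stable under multiplication by $A_n\otimes A_k$ and by the entries of the two matrices of size $n+k$. By the first paragraph, applied to $n+k$, the image is all of $R_{n+k}$. So Proposition \ref{prop:key} applies to $I_n$, and its generating weights satisfy $\mu_1\le1$.

Finally, transposing $X$ and $Y$ preserves the isospectral commuting variety, and hence its ideal $I_n$. It twists the action of $G$ by the inverse transpose automorphism. Therefore the set of generating weights of $I_n$ is stable under $\mu\mapsto(-\mu_n,\dots,-\mu_1)$. This gives $\mu_n\ge-1$.
\end{proof}

\begin{Theorem}\label{thm:main}
For every $n\ge1$, the scheme $\cX_n$ is reduced and is equal to the closure of the graph of $\alpha$. It is irreducible, normal, and Gorenstein of dimension $n^2+n$, and its canonical sheaf is the pullback of $\det\cB$.
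\end{Theorem}

\begin{proof}
Tensor the surjection of Proposition \ref{prop:presentation} with $\cP^*$ over $A_n$. We obtain an $S_n$-equivariant surjection $\cP^*\boxtimes C_n\to\cP^*\boxtimes_{A_n}R_n$. Over an affine open subset of $\Hilb_n$, its kernel is generated over $C_n$ by isotypic components of minor type. Now average over $S_n$, an operation that commutes with $G$ and $C_n$. Since $(\cP^*)^{S_n}=\cO\cdot\varepsilon$, we get a surjection
\[
\cO_{\Hilb_n\times\fC_n}\longrightarrow\cU
\]
whose kernel $\cJ$ is again generated by components of minor type.

By Proposition \ref{prop:U}, this surjection is restriction of functions to the graph of $\alpha$. So $\cJ$ is the ideal of the reduced closure $Z$ of the graph, and $Z$ is Cohen--Macaulay. The graph is smooth, and its complement in $Z$ has codimension at least two by Proposition \ref{prop:dimension}. Hence $Z$ is normal. The relative tangent bundle of $\alpha$ is $(\fg\otimes\cO)/\alpha^*\cB$, and $\Hilb_n$ has trivial canonical bundle. So the canonical bundle of the graph is the pullback of $\det\cB$. By normality the same holds on $Z$, which is therefore Gorenstein.

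It remains to prove that $\cJ$ equals the ideal $\cJ_0$ of $\cX_n$. The conditions \eqref{eq:X} hold on the graph, where $V\otimes\cO$ is locally isomorphic to $\alpha^*\cB$. Thus $\cJ_0\subseteq\cJ$.

For the converse, work over an affine open subset of $\Hilb_n$. The ideal $\cJ$ is generated by the matrix entries of elements $\phi\in(\cJ\otimes\End(\Wedge^kV))^G$ with $1\le k\le n$. By Proposition \ref{prop:FFT}, such a $\phi$ is a combination of operators coming from $\Gamma_k$, with coefficients in $\cO\otimes\Gamma_n$. The condition \eqref{eq:X} for the $n$-th exterior power says that the two maps from $\Gamma_n$, to $C_n$ and to $\cO_{\Hilb_n}$, agree modulo $\cJ_0$. Hence
\[
\phi\equiv a(X,Y)\pmod{\cJ_0}
\]
for some $a\in\cO\otimes\Gamma_k$. The operator $a(X,Y)$ then vanishes on the graph of $\alpha$. Since $\alpha$ is faithfully flat, $a$ annihilates $\Wedge^k\cB$. So the entries of $a(X,Y)$ lie in $\cJ_0$ by Proposition \ref{prop:representable}, and therefore so do those of $\phi$.
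\end{proof}

\subsection{Two consequences}

On closed points, Theorem \ref{thm:main} gives a test for degenerations of the regular representation.

\begin{Corollary}
Let $B$ be an $n$-dimensional quotient of $\CC[x,y]$, and let $M$ be an $n$-dimensional $\CC[x,y]$-module. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item For every $1\le k\le n$, we have $\Ann(\Wedge^kB)\subseteq\Ann(\Wedge^kM)$.
\item The pair $(B,M)$ is the special fiber of a flat family $(B_t,M_t)$ over a smooth connected curve, in whose general fiber $B_t$ is reduced and $M_t\cong B_t$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The pairs with $B$ reduced and $M\cong B$ form a dense open subset of the irreducible variety $\cX_n$. Every closed point lies on an irreducible curve meeting this subset.
\end{proof}

We finish with the isospectral commuting variety itself. Regard an element of $A_n\otimes\Gamma_k$ as a polynomial $a(p_1,\dots,p_n;q_1,\dots,q_k)$ in points of the plane that is symmetric in the $q_i$. Let $\mathfrak{a}_k$ be the ideal of those $a$ for which $a(p_1,\dots,p_n;p_{i_1},\dots,p_{i_k})=0$ whenever $i_1<\dots<i_k$.

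\begin{Corollary}\label{cor:isospectral}
The ideal of the isospectral commuting variety in $A_n\otimes\CC[\fg\times\fg]$ is generated by the entries of $XY-YX$ and the entries of the operators $a(X,Y)$ on $\Wedge^kV$, for $a\in\mathfrak{a}_k$ and $1\le k\le n$. The quotient by this ideal is a normal Gorenstein domain.
\end{Corollary}

\begin{proof}
By Proposition \ref{prop:presentation}, the coordinate ring of the variety is $(A_n\otimes C_n)/I_n=R_n$, which is normal and Gorenstein. When $(X,Y)$ is diagonal with entries $p_1,\dots,p_n$, the operator $a(X,Y)$ is diagonal with entries $a(p_1,\dots,p_n;p_{i_1},\dots,p_{i_k})$. The conjugates of these points are dense. So for $a\in A_n\otimes\Gamma_k$, the entries of $a(X,Y)$ lie in $I_n$ if and only if $a\in\mathfrak{a}_k$.

The equations for $k=n$ identify the two maps from $\Gamma_n$, to $A_n$ and to $C_n$. Modulo these equations, Propositions \ref{prop:FFT} and \ref{prop:presentation} show that $I_n$ is generated by the entries of operators of the form $a(X,Y)$.
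\end{proof}

\end{document}
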